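# Mapping class groups have irrational growth for some generating sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb asked whether the mapping class group Mod_g has rational growth with respect to every finite generating set. We show that the answer is no for every g ≥ 2. We construct two generating sets whose balls of radius n differ in size by exactly twice the number of partitions of 2n into powers of two. At least one of the two growth series therefore satisfies no algebraic differential equation. The construction also applies to braid groups, to SL_n(ℤ) and Out(F_n) for n ≥ 4, to Thompson's groups, and to F₂ × ℤ. We also determine which right-angled Artin groups have rational growth for every generating set.

## 1. Introduction

All generating sets in this paper are finite and symmetric. For convenience they contain the identity, which does not affect word length. The *growth function* and *growth series* of a group G with generating set S are

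$$\beta_S(n)=|S^n|,\qquad f_S(z)=\sum_{n\ge0}\beta_S(n)z^n .$$

Counting spheres instead of balls multiplies f_S by 1 − z. Following Duchin and Shapiro [DS], call G *pan-rational* if f_S is a rational function for every S.

In 2006 Farb posed the following problem [Fa, Question 3.13].

> Does Mod_g have rational growth function with respect to some set of generators? with respect to every set of generators?

We settle the second question.

### Previous results

Hyperbolic groups (Cannon [Ca], Gromov, Thurston), virtually abelian groups (Benson [Be]) and the integer Heisenberg group [DS] are pan-rational. In particular Mod₁ = SL₂(ℤ) is pan-rational. Rational growth for particular generating sets is known for Coxeter groups, braid groups [Ch] and right-angled Artin groups [Chi], among others.

Irrational growth series occur for groups of intermediate growth, for finitely presented groups with unsolvable word problem, and for some wreath products [Pa]. Stoll [St] proved that rationality can depend on the generating set: the five-dimensional Heisenberg group has both rational and transcendental growth series. His nilpotent examples and their variants are recorded in [DS] and [SaS] as the only known groups with both rational and irrational growth series.

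Mapping class groups are automatic [Mo], but it is open whether they have a geodesic automatic structure (see [DY]). To my knowledge, neither part of Farb's question had been answered for any g ≥ 2, and no automatic group was known to have an irrational growth series.

### New results

Let bp(n) be the number of partitions of n into powers of two. A power series is *hypertranscendental* if it satisfies no nontrivial algebraic differential equation over ℂ(z). Such a series is not rational, algebraic or D-finite.

**Theorem A.** *Let G be one of the following groups:*

1. *the mapping class group of an orientable surface of finite type and genus at least 2;*
2. *SL_n(ℤ), GL_n(ℤ), Aut(F_n) or Out(F_n) with n ≥ 4, or Sp_{2g}(ℤ) with g ≥ 2;*
3. *a braid group B_n with n ≥ 3, or K × ℤ where K is finitely generated and contains F₂;*
4. *a finitely generated group that contains F₂ × ℤ and virtually embeds in a right-angled Artin or Coxeter group, for example a finitely generated Coxeter group containing F₂ × ℤ;*
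5. *one of Thompson's groups F, T and V.*

*Then every finite subset of G is contained in generating sets S ⊂ S′ such that*

$$\beta_{S'}(n)-\beta_S(n)=2\,\mathrm{bp}(2n)\qquad\text{for all } n\ge1. \tag{1}$$

*At least one of f_S and f_{S′} is hypertranscendental. In particular, G is not pan-rational.*

Thus groups as simple as F₂ × ℤ and B₃ have both rational and hypertranscendental growth series. For right-angled Artin groups we also prove a converse.

**Theorem B.** *A finitely generated right-angled Artin group is pan-rational if and only if it is a free product of free abelian groups. Every other finitely generated right-angled Artin group has a hypertranscendental growth series.*

We do not answer the first part of Farb's question. The proof of Theorem A also does not determine which of the two series is hypertranscendental.

### The idea

The starting point is an example of Hermiller, Holt and Rees [HHR, §4]. They add redundant generators to a free group so that baⁿd is geodesic exactly when n is odd. The new generators give a second route to the same element, along which conjugating letters cancel. The route is available only if the word passes a parity test, and exponent sums rule out other shortcuts. They conclude that star-freeness of the geodesic language depends on the generating set.

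We use the same mechanism, with a second route that follows an automaton. A commuting element counts the steps, which allows the test to be non-regular.

This alone says nothing about the growth series, which counts all the elements of G, including those whose lengths we cannot compute. The main new step is an absorption property (Lemma 3). It makes the balls of S and S′ coincide outside an explicit set, so all the unknown terms cancel in (1).

Two other precedents should be credited. Garrabrant and Pak [GP] encoded automata in generating sets of linear groups to study cogrowth, which counts words rather than elements. Rafi and Verberne [RV] used specially chosen long generators to control geodesics in a mapping class group.

### The criterion

A *length function* on G is a map ℓ: G → [0,∞) with ℓ(1) = 0, ℓ(g⁻¹) = ℓ(g) and ℓ(gh) ≤ ℓ(g) + ℓ(h). It need not be proper.

**Definition.** A finitely generated group G is *admissible* if it has elements a, b, r, c and a length function ℓ such that the following hold, where H = ⟨a,b,r⟩.

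- **(A1)** The element c commutes with H.
- **(A2)** Distinct expressions $r^{e_0}x_1r^{e_1}\cdots x_kr^{e_k}$, with k ≥ 0, x_i ∈ {a,b} and e_i ∈ ℤ, represent distinct elements.
- **(A3)** $\ell(hc^k)=\max\{\ell(h),|k|\}$ for all h ∈ H and k ∈ ℤ.

Condition (A2) holds if a, b, r freely generate a free group.

**Theorem C.** *The conclusions of Theorem A hold for every admissible group.*

Sections 2–4 prove Theorem C. Section 5 shows that the groups in Theorem A are admissible, and Section 6 proves Theorem B.

## 2. A language and an automaton

Call a word over {a,b} *bad* if it has a factor (a consecutive subword) of the form

$$b\,a^i\,b\,v,\qquad i\ge0,\quad v\in\{a,b\}^*,\quad |v|=i+1 .$$

Otherwise call it *good*.

**Lemma 1.** *There are exactly bp(2n) good words of length n.*

*Proof.* Write a word of length n uniquely as

$$a^m\,(ba^{\lambda_1-1})\cdots(ba^{\lambda_k-1}),\qquad m,k\ge0,\quad \lambda_j\ge1 .$$

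A forbidden factor starts at the j-th letter b if and only if λ_{j+1} + ⋯ + λ_k > λ_j.

Put σ₀ = 2n, put σ_j = λ_j + ⋯ + λ_k for 1 ≤ j ≤ k, and put σ_j = 0 for j > k. This gives a bijection from the good words of length n to the eventually zero sequences of nonnegative integers satisfying σ₀ = 2n and σ_j ≥ 2σ_{j+1} for all j ≥ 0.

The substitution m_j = σ_j − 2σ_{j+1} identifies these sequences with the solutions of $\sum_{j\ge0}m_j2^j=2n$ in nonnegative integers. ∎

This is the known correspondence between non-squashing partitions and binary partitions; see [SlS].

Consider the following directed graph on four vertices α, μ, ν, ω. Each edge has a label and a duration. The letters x and x′ range over {a,b}.

| edge | label | duration |
|---|---|---|
| α → α | x | 1 |
| α → μ | b | 1 |
| μ → μ | aa | 3 |
| μ → ν | b | 1 |
| μ → ν | abx | 3 |
| ν → ν | xx′ | 1 |
| ν → ω | x | 1 |
| ω → ω | x | 1 |

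A *run* is a directed path from α to ω. Its *lag* is its total duration minus the length of its label.

Let w ↦ ŵ be the injective substitution a ↦ aa, b ↦ bb. Form a new graph 𝒜 by replacing each edge of label w and duration d with a directed path of d edges, whose labels are **nonempty** words with concatenation ŵ. This is possible because d ≤ 2|w| in every row of the table. The graph 𝒜 has loops labelled a² and b² at both α and ω.

**Lemma 2.** *For a word w of length n ≥ 1, the following are equivalent.*

1. *The word w is bad.*
2. *The word ŵ labels a path of n edges from α to ω in 𝒜.*
3. *The word ŵ is the concatenation of the labels of one or more paths from α to ω in 𝒜, having n edges in total.*

*Proof.* Suppose a run uses k loops at μ and k′ loops at ν. Its lag is k − k′. The labels of such runs are precisely the words

$$w_0\;b\,a^{i}\,b\,v\;w_1,\qquad i=2k+\varepsilon,\quad |v|=2k'+\varepsilon+1,\quad \varepsilon\in\{0,1\},$$

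where w₀ and w₁ are arbitrary. Hence a run of lag at most 0 has a bad label. Conversely, every bad word labels a run of lag exactly 0, obtained by taking k = k′ = ⌊i/2⌋.

The last statement gives (1) ⇒ (2), and (2) ⇒ (3) is trivial.

Assume (3). The paths come from runs whose labels concatenate to w. Their lags sum to n − |w| = 0, so one of them has lag at most 0. Its label is a bad factor of w, so w is bad. ∎

## 3. The two generating sets

Let G be admissible, and let X be a generating set containing the prescribed finite subset.

### Encoding the vertices

Put

$$U=\{\pm1,\pm4\},\qquad V=\{\pm2,\pm3\}.$$

We assign two finite sets of integers L(q) and R(q) to each vertex q of 𝒜. First set

$$L(\alpha)=U\cup\{0\},\quad R(\alpha)=U,\qquad L(\omega)=V,\quad R(\omega)=V\cup\{0\}.$$

For every other vertex q, let L(q) = R(q) be a block of four consecutive integers greater than 4. Choose disjoint blocks for different vertices.

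These sets have three properties.

- **(P1)** For each i ∈ L(q) there is u ∈ U with i + u ∈ L(q).
- **(P2)** For each j ∈ R(q) there is v ∈ V with j + v ∈ R(q).
- **(P3)** The set R(q) ∩ L(q′) contains a nonzero integer if and only if q = q′. Also, 0 ∈ L(q) only for q = α, and 0 ∈ R(q) only for q = ω.

To check (P1), use the moves 0 ↔ u at α, the moves 2 ↔ 3 and −2 ↔ −3 at ω, and steps ±1 in a block. To check (P2), use the moves 1 ↔ 4 and −1 ↔ −4 at α, the moves 0 ↔ v at ω, and steps ±2 in a block. Property (P3) is immediate.

### The generators

Read words over {a,b} as elements of H. Define the finite sets

$$
\begin{aligned}
P_0&=\{\,r^{-i}\,w\,r^{j}\;:\;q\xrightarrow{\,w\,}q'\text{ is an edge of }\mathcal A,\ i\in L(q),\ j\in R(q')\,\},\\
Y_0&=\{a^2,b^2\},\qquad Q=P_0\cup Y_0,\\
Z&=\{\,r^{i}\,e\,r^{j}\;:\;e\in X\cup QQ^{-1}\cup Q^{-1}Q,\ \ |i|,|j|\le2\,\}.
\end{aligned}
$$

The set Z is symmetric and contains X. Choose an integer N larger than every value of ℓ on Z ∪ Q, and put

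$$t=c^N,\qquad P=P_0t,\qquad Y=Y_0t .$$

Our generating sets are

$$S=Z\cup P\cup P^{-1},\qquad S'=S\cup Y\cup Y^{-1}.$$

Write Y⁻ⁿ for (Y⁻¹)ⁿ.

**Lemma 3 (absorption).** *For every n ≥ 1,*

$$(S')^n=S^n\cup Y^n\cup Y^{-n}.$$

*Proof.* We first show that ys and sy lie in S² for all y ∈ Y and s ∈ S.

If s ∈ P⁻¹, the factors t cancel by (A1). Then ys ∈ QQ⁻¹ and sy ∈ Q⁻¹Q, so both lie in Z ⊂ S².

Now let s ∈ P ∪ Z. The loops of 𝒜 at α and ω show that

$$yr^{u}\in P\quad(u\in U),\qquad r^{-v}y\in P\quad(v\in V).$$

We have

$$ys=(yr^{u})(r^{-u}s),\qquad sy=(sr^{v})(r^{-v}y).$$

So it suffices to find u ∈ U with $r^{-u}s\in S$ and v ∈ V with $sr^v\in S$.

- If $s=r^{-i}wr^jt\in P$, then (P1) and (P2) supply u and v.
- If $s=r^ier^j\in Z$, choose u ∈ {±1} with |i − u| ≤ 2 and v ∈ {±2} with |j + v| ≤ 2.

This proves YS ∪ SY ⊂ S². Taking inverses gives SY⁻¹ ∪ Y⁻¹S ⊂ S². We also have YY⁻¹ ∪ Y⁻¹Y ⊂ Z ⊂ S².

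Consider a product of n elements of S′ whose factors are neither all in Y nor all in Y⁻¹. If it has no factor in S, then a factor in Y is adjacent to a factor in Y⁻¹, and we replace this pair with two elements of S. So we may assume that some factor lies in S.

As long as a factor outside S remains, some such factor is adjacent to a factor in S. Replace that pair with two elements of S. This preserves the product and the number of factors, and reduces the number of factors outside S. Hence the product lies in Sⁿ.

The reverse inclusion is clear. ∎

We record a consequence of (A3). If $c^k=h\in H$, then $0=\ell(h^{-1}c^k)\ge|k|$. Hence

$$\text{the cosets } Ht^m\ (m\in\mathbb Z)\text{ are pairwise disjoint.} \tag{2}$$

**Lemma 4.** *For every n ≥ 1 we have Sⁿ ∩ Htⁿ = Pⁿ.*

*Proof.* Clearly Pⁿ ⊂ Sⁿ ∩ Htⁿ. Conversely, suppose that htⁿ = s₁⋯s_n with h ∈ H and s_k ∈ S.

By (A3) and the choice of N, the function ℓ equals N on P ∪ P⁻¹ and is less than N on Z. Since

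$$Nn\le\ell(ht^n)\le\ell(s_1)+\cdots+\ell(s_n),$$

every s_k lies in P ∪ P⁻¹. If m of them lie in P⁻¹, the product lies in $Ht^{n-2m}$. By (2), m = 0. ∎

**Lemma 5.** *Let w ∈ {a,b}ⁿ with n ≥ 1. Then ŵtⁿ ∈ Pⁿ if and only if w is bad.*

*Proof.* An element of Pⁿ is given by n edges $q_k\xrightarrow{w_k}q_k'$ of 𝒜, not necessarily consecutive, together with integers i_k ∈ L(q_k) and j_k ∈ R(q′_k). It equals

$$r^{-i_1}\,w_1\,r^{\,j_1-i_2}\,w_2\cdots r^{\,j_{n-1}-i_n}\,w_n\,r^{\,j_n}\;t^n .$$

The words w_k are nonempty. By (A2), this element equals ŵtⁿ if and only if

$$i_1=0,\qquad j_k=i_{k+1}\ \ (1\le k<n),\qquad j_n=0,\qquad w_1\cdots w_n=\hat w. \tag{3}$$

Suppose (3) holds. By (P3), q₁ = α and q′_n = ω. Also, for each k < n, either q′_k = q_{k+1} or (q′_k, q_{k+1}) = (ω, α). The sequence of edges therefore splits into paths from α to ω. By Lemma 2, w is bad.

Conversely, suppose w is bad. By Lemma 2, ŵ labels a path of n edges from α to ω. Take i₁ = j_n = 0. At each intermediate vertex q of the path, take j_k = i_{k+1} in R(q) ∩ L(q), which is nonempty by (P3). Then (3) holds. ∎

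## 4. Proof of Theorem C

By (A1) and (A2), the map w ↦ ŵtⁿ is a bijection from {a,b}ⁿ to Yⁿ. By Lemmas 4 and 5, it sends the good words onto Yⁿ ∖ Sⁿ. Lemma 1 therefore gives

$$|Y^n\setminus S^n|=\mathrm{bp}(2n).$$

Since S is symmetric, Y⁻ⁿ ∖ Sⁿ has the same size. The sets Yⁿ and Y⁻ⁿ are disjoint by (2). Lemma 3 now gives equation (1).

Put

$$\Pi(z)=\sum_{n\ge0}\mathrm{bp}(n)z^n=\prod_{j\ge0}\frac1{1-z^{2^j}} .$$

Deleting the parts equal to 1 from a binary partition of 2n and halving the other parts shows that bp(2n) = bp(0) + ⋯ + bp(n). Hence (1) says that

$$f_{S'}(z)-f_S(z)=\frac{2\,\Pi(z)}{1-z}-2. \tag{4}$$

For 0 < z < 1 we have $1-z^{2^j}\le2^j(1-z)$. Keeping only the first k factors of the product gives

$$\Pi(z)\ge 2^{-k^2}(1-z)^{-k}\qquad\text{for every }k .$$

An algebraic function grows at most like a fixed power of (1 − z)⁻¹ as z → 1⁻. So Π is not algebraic, and by (4) the series f_S and f_{S′} cannot both be algebraic. This elementary argument already shows that G is not pan-rational.

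For the stronger conclusion we use the following consequence of [ADH, Theorem 1.2, Case M].

> If φ ∈ ℂ[[z]] satisfies φ(z²) = ρ(z)φ(z) with ρ ∈ ℂ(z), then φ either lies in ℂ(z^{1/j}) for some j ≥ 1 or is hypertranscendental.

We have Π(z²) = (1 − z)Π(z), and Π is not algebraic. So Π is hypertranscendental. The differentially algebraic power series form a ring containing ℂ[z]. By (4), at least one of f_S and f_{S′} lies outside this ring. ∎

**Remark.** Appending the factor 1 ∈ S to a product and applying the proof of Lemma 3 gives (S′)ⁿ ⊂ Sⁿ⁺¹. Thus the two word metrics differ by at most 1.

## 5. Proof of Theorem A

It remains to show that the listed groups are admissible.

### Cases 1 and 2

Let

$$M=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \lambda=\frac{3+\sqrt5}{2}.$$

The matrix M is symmetric with eigenvalues λ and λ⁻¹. Hence $\|M^k\|=\lambda^{|k|}$ in the Euclidean operator norm. Fix matrices M_a, M_b, M_r that freely generate a free subgroup of rank three in SL₂(ℤ).

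**Lemma 6.** *Let G be finitely generated, and let ρ: G → GL_d(ℝ) be a homomorphism with d ≥ 4. Suppose that c ∈ G commutes with a, b, r ∈ G, and that*

$$\rho(c)=\mathrm{diag}(M,I_2,I_{d-4}),\qquad \rho(x)=\mathrm{diag}(I_2,M_x,I_{d-4})\quad(x=a,b,r).$$

*Then G is admissible.*

*Proof.* Condition (A1) is assumed. The elements a, b, r freely generate a free group because their images do, so (A2) holds. Define

$$\ell(g)=\log_\lambda\max\{\|\rho(g)\|,\ \|\rho(g)^{-1}\|\}.$$

This is a length function, since the norm is submultiplicative. The norm of a block diagonal matrix is the largest of the norms of its blocks, which gives (A3). ∎

Let Σ be an orientable surface of finite type and genus g ≥ 2. Its mapping class group is finitely generated. It acts on the first homology of the closed surface obtained by filling in the punctures and boundary components. Choose g disjoint one-holed tori Σ₁, …, Σ_g in Σ, and take a homology basis consisting of two curves meeting once in each torus. Let ρ be the resulting representation.

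The Dehn twists about the two curves in Σ_i generate a group that acts as SL₂(ℤ) on the i-th block and trivially on the other blocks. We can therefore choose c supported in Σ₁, and a, b, r supported in Σ₂, with the images required by Lemma 6. Mapping classes with disjoint supports commute. This proves case 1 and answers Farb's question.

The groups SL_n(ℤ), GL_n(ℤ) and Sp_{2g}(ℤ) in case 2 contain the block diagonal subgroup SL₂(ℤ) × SL₂(ℤ), so Lemma 6 applies directly.

For Aut(F_n) and Out(F_n), let ρ be the action on the abelianization of F_n = ⟨x₁, …, x_n⟩. The map Aut(F₂) → GL₂(ℤ) is onto. Lift M to an automorphism of ⟨x₁,x₂⟩, and lift M_a, M_b, M_r to automorphisms of ⟨x₃,x₄⟩. Extend each lift by fixing the remaining basis elements. Lemma 6 applies again.

### Cases 3 and 4

**Lemma 7.** *Let G be finitely generated, and let π be a homomorphism from G onto a virtually abelian group. Suppose that π(c) has infinite order and that the centralizer of c contains a nonabelian free group. Then G is admissible.*

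*Proof.* The kernel of π meets that free group in a nontrivial normal subgroup, which is again nonabelian and free. Choose a, b, r in this subgroup that freely generate a free group of rank three. Then (A1) and (A2) hold.

The finitely generated virtually abelian group π(G) acts properly by isometries on a Euclidean space, with a finite-index subgroup acting by translations. Replace c by a power and rescale, so that π(c) is a translation of length 1. Put ℓ(g) = d(0, π(g)·0). Then ℓ(h) = 0 and ℓ(hcᵏ) = |k| for h ∈ H, which gives (A3). ∎

For B_n, take π to be the exponent sum and c to be the full twist, which is central. The group B_n contains F₂ when n ≥ 3. For K × ℤ, take π to be the projection to ℤ and c to be a generator of that factor. This proves case 3.

In case 4, let c generate the second factor of a subgroup F₂ × ℤ. By [Mi, Corollary 1.6], if G has a finite-index subgroup that embeds in a right-angled Artin or Coxeter group, then every cyclic subgroup of G is a retract of a finite-index subgroup. So there are a finite-index subgroup G₀ containing c and a homomorphism φ: G₀ → ℤ with φ(c) = 1.

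Let G₁ be the normal core of G₀. The group G/[G₁,G₁] is virtually abelian. The image of c in it has infinite order, because φ vanishes on [G₁,G₁]. Thus Lemma 7 applies. Every finitely generated Coxeter group virtually embeds in a right-angled Coxeter group [HW], which justifies the example in case 4.

### Case 5

View Thompson's groups as groups of right-continuous piecewise linear bijections of [0,1). Let ℓ(g) be the maximum of |log₂ s| over the slopes s of g. By the chain rule, ℓ is a length function.

Let c ∈ F have slopes 2, 1 and 1/2 on [0,1/8], [1/8,1/4] and [1/4,1/2] respectively, and be the identity elsewhere. Then ℓ(c) = 1 and cᵏ has slope 2ᵏ at 0, so ℓ(cᵏ) = |k|. Conditions (A1) and (A3) therefore hold for every H supported in [1/2,1).

Choose a nontrivial a ∈ F supported in [1/2,1), and an open interval J ⊂ (1/2,1) whose translates aⁱJ are pairwise disjoint. Choose nontrivial r, d ∈ F with disjoint supports in J. Then ⟨a,r,d⟩ is the wreath product ⟨r,d⟩ ≀ ⟨a⟩ ≅ ℤ² ≀ ℤ.

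Put b = da. Given an expression as in (A2), let ε_i = 1 if x_i = b and ε_i = 0 if x_i = a, and put ε_{k+1} = 0. Then

$$r^{e_0}x_1r^{e_1}\cdots x_kr^{e_k}=\Big(\prod_{i=0}^k a^i\,r^{e_i}d^{\,\varepsilon_{i+1}}a^{-i}\Big)a^k .$$

This element of the wreath product determines k and all the e_i and ε_i. So (A2) holds, and Theorem A is proved. ∎

## 6. Proof of Theorem B

Suppose the defining graph of a right-angled Artin group has two distinct nonadjacent vertices with a common neighbour c. The two vertices generate a free group of rank two centralizing c. Lemma 7 applies with π the abelianization, so Theorem C gives a hypertranscendental growth series.

If there are no such vertices, the graph is a disjoint union of complete graphs, and the group is a free product of free abelian groups. Theorem B therefore follows from the next proposition. Its proof combines Cannon's method of finitely many types [Ca] with lattice-point counting, as in [Be].

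**Proposition 8.** *A free product G = A₁ ∗ ⋯ ∗ A_m of finitely generated free abelian groups is pan-rational.*

A subset of ℤᵈ is *semilinear* if it is a finite union of sets v + ℕp₁ + ⋯ + ℕp_k. We use three standard facts [ES, GS].

- **(S1)** In a finite directed graph with edge labels in ℤᵈ, the sums of the labels along paths between two given vertices form a semilinear set.
- **(S2)** The semilinear sets are exactly the sets that are first-order definable in (ℤ, +, <).
- **(S3)** Every semilinear set is a finite disjoint union of sets v + ℕp₁ + ⋯ + ℕp_k with p₁, …, p_k linearly independent.

These have the following consequence.

- **(S4)** Let E ⊂ ℤᵈ × ℤ be semilinear, and suppose that for each n₀ only finitely many (x,n) ∈ E have n ≤ n₀. Then the Laurent series $\sum_{(x,n)\in E}z^n$ is rational.

Indeed, the finiteness assumption forces every p_j in (S3) to have positive last coordinate. Each piece then contributes a monomial times a product of geometric series.

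*Proof of Proposition 8.* Fix a generating set S, and write |g| for S-length. Let Γ be the Cayley graph of G for the union of bases of the A_i. Let B be a ball about 1 in Γ that contains S. Let D ≥ 1 be its radius, and put K = max{|u| : u ∈ B}. We use the following observation.

> (∗) If every path in Γ from p to q contains the vertex x, then every S-path from a point of pB to a point of qB has a vertex in xB.

To see this, join p, the successive vertices of the S-path, and q by geodesics in Γ. The resulting path contains x, and each of its vertices is within Γ-distance D of a vertex of the S-path.

**Step 1. For u, v ∈ B, the function x ↦ |u⁻¹xv| on A_i has semilinear graph.**

Let y be a vertex of an S-geodesic from u to xv. Write y = x′h, where x′ ∈ A_i and the free product normal form of h does not begin in A_i. Every path in Γ from y to A_i contains x′.

By (∗), the geodesic has a vertex in x′B at or before y, and another at or after y. These two vertices are at S-distance at most 2K, so |h| ≤ 3K. Thus the geodesic lies in the subgraph of the S-Cayley graph spanned by $A_iS^{3K}$.

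The group A_i acts freely on this subgraph, with finitely many orbits of vertices and directed edges. Choose representatives for the vertex orbits, and label each edge of the quotient by the pair (its displacement in A_i, 1). By (S1), the set of pairs (x,n) such that u is joined to xv by a path of length n in the subgraph is semilinear. The least such n is |u⁻¹xv|, so the claim follows from (S2).

**Step 2. Finitely many types determine all changes in length.**

For g ∈ G, define a function θ_g: B → {−K, …, K} by θ_g(u) = |gu| − |g|. The *type* of g is the pair (θ_g, i), where A_i contains the last syllable of g, and i = 0 if g = 1. There are finitely many types.

Let x ∈ A_j ∖ {1} with j ≠ i. Every path in Γ from 1 to gx contains g. By (∗) and the triangle inequality,

$$|gxv|-|g|=\min_{u\in B}\big(\theta_g(u)+|u^{-1}xv|\big)\qquad(v\in B).$$

Hence the increment |gx| − |g| and the type of gx depend only on x and the type of g. For each fixed type of g, they are definable functions of x, by Step 1 and (S2).

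**Step 3. Summation.**

For each type σ that occurs, fix an element g_σ of that type. Define a finite matrix 𝐌 by

$$\mathbf M_{\sigma\sigma'}=\sum_x z^{|g_\sigma x|-|g_\sigma|}.$$

The sum is over the syllables x that can be appended to the normal form of g_σ to give an element of type σ′. The exponent is at least |x| − 2|g_σ|. So Step 2 and (S4) show that every entry is a rational Laurent series.

By Step 2, the entries of 𝐌ᵏ are the corresponding sums over extensions h with k syllables. Such an h has |h| ≥ k/D, so every exponent in row σ is at least k/D − 2|g_σ|. Thus 𝐌ᵏ → 0 in the z-adic topology. It follows that

$$\sum_{k\ge0}\mathbf M^k=(I-\mathbf M)^{-1},$$

and this matrix has rational entries.

By uniqueness of normal forms, the sum of the entries in the row of the type of 1 is $\sum_{g\in G}z^{|g|}=(1-z)f_S(z)$. Hence f_S is rational. ∎
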